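\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{problem}[theo]{Problem}
\newtheorem{example}[theo]{Example}
\newtheorem{remark}[theo]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title{On vector fields and automorphisms\\ of a smooth ample divisor}
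\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth ample divisor in a complex projective manifold $Y$ of dimension at least three. We prove that $X$ has no nonzero vector fields, unless $Y$ is covered by rational curves $C$ with $X\cdot C=1$ or $X$ is a quadric in a projective space. With the same exceptions, smooth polarized models of such divisors over $\CC[\![t]\!]$ are unique. In particular, the Matsumura--Monsky finiteness theorem holds for smooth hypersurfaces of degree at least two in every polarized variety, the quadric being the only exception.
\end{abstract}
\maketitle

\section{Introduction}
We work over the field $\CC$, and varieties are assumed irreducible. Let $Y$ be a projective variety of dimension $n\ge3$ and $X\subset Y$ a smooth ample Cartier divisor. We denote by $A=\cO_Y(X)$ the corresponding line bundle and by $N=A|_X$ the normal bundle.

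The automorphisms of $X$ preserving the class of $N$ form a linear algebraic group $\Aut(X,N)$. Its Lie algebra is contained in $H^0(X,T_X)$, so this group is finite whenever $X$ has no vector fields. The following result is classical.

\begin{theo}[Kodaira--Spencer \cite{KS}, Matsumura--Monsky \cite{MM}]
If $X\subset\PP^n$ is a smooth hypersurface of degree at least $3$, then $H^0(X,T_X)=0$ and the group $\Aut(X,N)$ is finite.
\end{theo}

O.~Benoist \cite{Ben} extended the finiteness to smooth complete intersections other than quadrics and proved that their moduli stacks are separated. V.~Przyjalkowski and C.~Shramov \cite{PS} established the finiteness for smooth weighted complete intersections. For other ambient varieties the question has remained open. It was recently taken up by D.~Bunnett and C.~Namanya in the following form.

\begin{problem}[see {\cite[Section 1]{BN}}]\label{problem}
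For which linear systems does every smooth member have a finite, or at least discrete, automorphism group?
\end{problem}

They obtained a cohomological criterion, which is valid in any characteristic and for orbifolds as well.

\begin{theo}[Bunnett--Namanya, {\cite[Theorem 1.1]{BN}}]
Assume that $Y$ is smooth and that
\[
H^q\bigl(Y,\Omega_Y^{n-q-i}\otimes\omega_Y^{-1}\otimes A^{-q-1}\bigr)=0
\quad\text{for all } q\ge0 \text{ and } i=1,2.
\]
Then $H^0(X,T_X)=0$.
\end{theo}

These conditions are checked in \cite{BN} by means of Bott vanishing, for certain linear systems on toric varieties. Another approach is to extend the automorphisms of $X$ to $Y$. A.~Quedo \cite{Que} did so, under some further hypotheses, when $A$ is a power of a normally generated line bundle and the exponent exceeds the degrees of the equations of $Y$. Our criterion needs no assumptions on cohomology, equations or base points.

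\begin{definition}
A \emph{line} (resp.\ a \emph{conic}) on a polarized variety $(Y,A)$ is a rational curve $C$ with $A\cdot C=1$ (resp.\ $A\cdot C=2$). We say that $Y$ is \emph{covered by lines} if there is a line through its general point.
\end{definition}

\begin{theo}\label{main}
Let $X$ be a smooth ample divisor in a smooth projective variety $Y$ of dimension $n\ge3$. Suppose that $(Y,A)$ is not covered by lines and is not isomorphic to $(\PP^n,\cO(2))$. Then $H^0(X,T_X)=0$. In particular, $\Aut(X,N)$ is finite, and $\Aut X$ is finite if $X$ is a Fano variety.
\end{theo}

For a non-primitive ample linear system this gives a complete answer to Problem~\ref{problem}, and here the ambient variety may be singular.

\begin{theo}\label{multiple}
Let $L$ be an ample line bundle on a projective variety $Y$ of dimension $n\ge3$, and let $X\in|L^m|$ be a smooth divisor, where $m\ge2$. Then either $H^0(X,T_X)=0$ and $\Aut(X,L|_X)$ is finite, or $m=2$ and $(X,L|_X)$ is a quadric $(Q^{n-1},\cO(1))$.
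\end{theo}

Put $R=\CC[\![t]\!]$ and $K=\CC(\!(t)\!)$. By a theorem of T.~Matsusaka and D.~Mumford \cite{MaMu}, an isomorphism between the generic fibres of two smooth polarized families over $R$ extends to the families, provided that the special fibres are not ruled. We deduce Theorem~\ref{main} from a result of the same kind which allows ruled fibres.

\begin{theo}\label{models}
Let $\cY$ be a smooth projective $R$-scheme and $\cX\subset\cY$ an ample divisor, smooth over $R$, with normal bundle $\cN$. Suppose that the special fibres $X\subset Y$ satisfy the assumptions of Theorem~\ref{main}. Let $\cX'$ be any smooth projective $R$-scheme with an ample line bundle $\cN'$. Then every isomorphism $(\cX,\cN)_K\cong(\cX',\cN')_K$ extends to an isomorphism $\cX\cong\cX'$.
\end{theo}

Note that $\cX'$ is not assumed to be a divisor in anything. In Sections~\ref{comparison} and~\ref{extremal} we compare two models of the pair $(Y_K,X_K)$, and in Section~\ref{extension} we construct a model of $Y_K$ around $\cX'$. Theorems~\ref{main} and~\ref{multiple} are proved in Section~\ref{fields}. The last section contains applications and examples. The primitive systems for which $Y$ is covered by lines are not classified here; both answers to Problem~\ref{problem} occur among them.

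Several of our tools have well-known prototypes. Weights of equations are compared with weights of coordinates in \cite{Ben} for complete intersections, and in \cite{Sch} and \cite[Section~2]{Per} for finite-dimensional algebras. The rescaling in Section~\ref{comparison} is an algebraic form of Brody's lemma \cite{Bro}. The topological step in Section~\ref{extremal} is a variant of the Bloch--Gieseker theorem \cite{BG}. Section~\ref{extension} combines the obstruction theory of formal neighbourhoods \cite{Gra} with Pinkham's deformations of negative weight \cite{Pin}, in the spirit of Langton's valuative argument \cite{Lan}.

Let us also mention related results on manifolds that cannot be ample divisors, see \cite{Som,Fuj}. K.~Watanabe \cite{Wat} classified the polarized manifolds containing a homogeneous variety as an ample divisor. In Theorem~\ref{main} a single vector field takes the place of homogeneity.

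\section{Comparison of two models}\label{comparison}
By a \emph{pair} $(Y,X)$ we mean a projective variety of dimension $n\ge3$ with a smooth ample Cartier divisor. Then $X$ is connected, and $Y$ is smooth along $X$, hence has finitely many singular points. Lines and conics are taken with respect to $A=\cO_Y(X)$. A \emph{model} $(\cY,\cX)$ is a flat projective $R$-scheme with an ample effective Cartier divisor, smooth over $R$, whose special fibre $(Y,X)$ is a pair. In particular, $Y$ is reduced and irreducible. A generic fibre is said to be covered by lines if this holds over $\overline K$.

Lines form a proper family, so their union is closed. We need the following standard facts, see \cite[Sections II.2, II.3 and II.5]{Kol}.

\begin{lemma}\label{lines}
Let $\mathcal Z$ be a flat projective polarized $R$-scheme whose special fibre $Z$ is a variety.
\begin{itemize}
\item[(a)] If the generic fibre is covered by lines, then so is $Z$.
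\item[(b)] If the lines contained in the smooth locus of $Z$ sweep out a dense subset, then the generic fibre is covered by lines.
\item[(c)] If $(Y,X)$ is a pair and $(X,N)$ is covered by lines, then so is $Y$.
\item[(d)] Suppose that a polarized variety $Y$ is covered by lines through a point $q$. Then there are a $\PP^1$-bundle $\cU\to H$ over a normal projective variety, a section $\sigma\subset\cU$, and a surjective morphism $\ev\colon\cU\to Y$ which maps the fibres birationally onto lines, contracts $\sigma$ to $q$, and is finite over $Y\setminus\{q\}$.
\end{itemize}
\end{lemma}
\begin{proof}
A specialization of a line is a line, whence (a). In (b) a general line is free, so it lifts to a free line on the generic fibre. A free line on $X$ is free on $Y$ since $N$ is ample, and (c) follows. In (d) take a covering component of the normalized space of pointed lines through $q$. By bend-and-break, only finitely many of its members pass through any other given point.
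\end{proof}

Let $(\cY,\cX)$ and $(\cY',\cX')$ be two models with the same generic fibre $(Y_K,X_K)$, and let $E$ be the function field of $Y_K$. Choose $k$ such that $k\cX$ and $k\cX'$ are very ample. Then $H^0(\cY,\cO(k\cX))$ and $H^0(\cY',\cO(k\cX'))$ are lattices in the same $K$-subspace of $E$, and $1$ is a primitive vector of both. Take their bases
\[
x=(x_0,\ldots,x_M),\qquad x'=(x'_0,\ldots,x'_M),\qquad x_0=x_0'=1,
\]
regarded as columns. They embed $Y$ and $Y'$ in $\PP^M$ as nondegenerate subvarieties.

Denote by $v$ the valuation of $E$ given by the order of vanishing along $Y$. It has uniformizer $t$ and residue field $\CC(Y)$. For a vector, a matrix or a polynomial, $v$ means the minimum over all entries or coefficients. Write $x'=gx$ with $g\in\mathrm{GL}_{M+1}(K)$ and define $\alpha,\beta$ by
\begin{equation}
v(g)=-k\alpha,\qquad v(g^{-1})=-k\beta .
\end{equation}
We have $\alpha,\beta\ge0$ because $x_0=x_0'$. If $\alpha=\beta=0$, then the lattices coincide and so do the models.

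Let $G$ and $G'$ be the reductions modulo $t$ of $t^{k\alpha}g$ and $t^{k\beta}g^{-1}$. They define rational maps $Y\dashrightarrow Y'$ and $Y'\dashrightarrow Y$. We denote the closures of their images by $F'\subset Y'$ and $F\subset Y$. The centre of $v$ on $\cY'$ is the generic point of $F'$, and $v(x')=-k\alpha$.

Assume now that $\alpha>0$. Since $v(x'_0)>v(x')$, we have $F'\subset X'$. Choose an affine open set $W\subset\cY'$ which meets $F'$, is smooth over $R$, and has \'etale coordinates $z_1,\ldots,z_n$ such that $z_1$ is an equation of $\cX'$. Then $v\ge0$ on $\cO(W)$. The entries of the vector $h=z_1^kx'$ are regular on $W$ and have no common zeros. Hence $v(h)=0$ and
\begin{equation}
v(z_1)=\alpha .
\end{equation}

Consider the Taylor expansion in these coordinates,
\[
\tau\colon E\to E[\![\xi_1,\ldots,\xi_n]\!],\qquad \tau(\varphi)=\sum_I\frac{\partial^I\varphi}{I!}\,\xi^I .
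\]
This is a homomorphism of $K$-algebras sending $\cO(W)$ into $\cO(W)[\![\xi]\!]$. Let $\tau_j$ be its component of degree $j$. Put
\begin{equation}\label{Xi}
\Xi=z_1^{-k}\,\tau(z_1^kx)=z_1^{-k}\,g^{-1}\tau(h),
\end{equation}
and let $\Xi_j$ be the component of $\Xi$ of degree $j$ in $\xi$. Then
\begin{equation}\label{bounds}
\Xi_0=x,\qquad v(\Xi_j)\ge-k(\alpha+\beta),
\end{equation}
and the zeroth entry of $\Xi$ equals $(1+\xi_1/z_1)^k$. Therefore the maximum
\[
w=\max_{j\ge1}\frac{-v(\Xi_j)}{j}
\]
exists, and the zeroth entry shows that $w\ge\alpha$.

After adjoining a root of $t$, which does not change the residue field, we may reduce the series $\Xi(t^w\xi)$. By (\ref{bounds}) the result is a non-constant polynomial vector $P(\xi)$ with coefficients in $\CC(Y)$, and
\begin{equation}\label{degree}
\deg P\le\frac{k(\alpha+\beta)}{w}\le k\Bigl(1+\frac{\beta}{\alpha}\Bigr).
\end{equation}
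Let $P_y$ be the specialization of $P$ at a general point $y\in Y$. It has the following properties.
\begin{itemize}
\item[(P1)] The vector $P_y(0)$ represents $y$, and $P_y$ takes values in the affine cone over $Y$.
\item[(P2)] The vector $GP_y(\xi)$ is nonzero and does not depend on $\xi$.
\end{itemize}
Indeed, $\Xi$ is proportional to $\tau(x)$, so it satisfies the homogeneous equations of $\cY$. This gives (P1). Further,
\[
t^{k\alpha}g\,\Xi(t^w\xi)=(t^\alpha/z_1)^k\,\tau(h)(t^w\xi).
\]
As $w>0$, the right side has a constant nonzero reduction, and (P2) follows.

\begin{lemma}\label{curve}
Let $Q(\lambda)$ be a polynomial vector of degree $j\ge1$ in one variable satisfying {\rm(P1)} and {\rm(P2)}. If $j<2k$, then there is a line through $y$. If $j=2k$, then there is a line or a conic through $y$ and the point represented by the leading coefficient of $Q$.
\end{lemma}
\begin{proof}
By (P2) the entries of $Q$ have no common zeros. Hence $Q$ defines a morphism $\PP^1\to Y$ under which $A^k$ pulls back to $\cO(j)$. So $k$ divides $j$, and the $A$-degree of the image divides $j/k$.
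\end{proof}

\begin{proposition}\label{equality}
Suppose that $\alpha>0$, $\alpha\ge\beta$, and $Y$ is not covered by lines. Then $\alpha=\beta=w$ and $\deg P=2k$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{curve} to $Q(\lambda)=P_y(\lambda\xi)$ with general $y$ and $\xi$. We get $\deg P\ge2k$, so that equalities hold throughout (\ref{degree}).
\end{proof}

\section{Extremal pairs and quadrics}\label{extremal}
In this section we study the case of equality in (\ref{degree}).

\begin{definition}
A pair $(Y,X)$ is called \emph{extremal} if $Y$ is not covered by lines, and some point $q\in X$ is joined to a general point of $Y$ by a conic.
\end{definition}

\begin{theo}\label{twomodels}
Let $(\cY,\cX)$ and $(\cY',\cX')$ be models with the same generic fibre, such that neither $Y$ nor $Y'$ is covered by lines. Then either the models coincide, or the pair $(Y,X)$ is extremal.
\end{theo}
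\begin{proof}
Suppose that the models differ. Applying Proposition~\ref{equality} to one of them, we get $\alpha=\beta>0$. Now this proposition applies to both, and we keep the notation of Section~\ref{comparison}. In particular, $F\subset X$ and $F'\subset X'$.

First we describe the top component $P_{2k}$ of $P$. Let $c\in\CC(Y)^\times$ be the residue of $t^\alpha/z_1$. The zeroth entry of $P$ is $(1+c\xi_1)^k$. By (\ref{Xi}),
\[
t^{2k\alpha}\,\Xi_j=(t^\alpha/z_1)^k\,(t^{k\alpha}g^{-1})\,\tau_j(h).
\]
The reduction of the right side is $c^k$ times the value of $\tau_j(G'h)$ at the generic point of $F'$. The left side reduces to zero for $j<2k$, since $v(\Xi_j)\ge-j\alpha$, and it reduces to $P_{2k}$ for $j=2k$.

Let $A'=\cO_{Y'}(X')$. We see that the vector $G'x'$ of sections of $(A')^k$ vanishes to order at least $2k$ at a general point of $F'$. Since $Y'$ is smooth along $F'$, this holds at every point $p\in F'$. The terms of order $2k$ give homogeneous maps
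\[
\Theta_p\colon T_pY'\to\CC^{M+1}\otimes(A'_p)^{k}
\]
of degree $2k$, depending regularly on $p\in F'$. They take values in the cone over $F$, because $G'x'$ does. In our local coordinates,
\begin{equation}\label{top}
(P_y)_{2k}=c(y)^k\,\Theta_p\qquad\text{for general } y\in Y \text{ and } p=G(y).
\end{equation}

We claim that for such $p$ the origin is not in the closure of the set $\{\Theta_p(\xi)\mid\xi_1=1\}$. Otherwise take a sequence $\xi^{(i)}$ with $\xi^{(i)}_1=1$ and $\Theta_p(\xi^{(i)})\to0$, and put
\[
\rho_i=\max_{1\le j\le2k}\bigl\|(P_y)_j(\xi^{(i)})\bigr\|^{1/j}.
\]
The zeroth entry of $(P_y)_k$ gives $\rho_i\ge|c(y)|>0$. The polynomials $P_y(\lambda\xi^{(i)}/\rho_i)$ in $\lambda$ have bounded coefficients, and each has a coefficient of norm $1$ in some positive degree. By (\ref{top}) their coefficients of degree $2k$ tend to zero. So a subsequence converges to a non-constant polynomial of degree less than $2k$ satisfying (P1) and (P2). By Lemma~\ref{curve} there is a line through $y$, a contradiction.

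Next we show that $\Theta_p$ dominates $F$. Put $d=\dim F$ and $d'=\dim F'$. Let $\mathbb A\to F'$ be the bundle of tangent directions to $Y'$ that are transversal to $X'$. It is locally trivial with fibre $\CC^{n-1}$. If $f$ denotes the canonical section of $A'$, then the formula
\[
\psi(p,\xi)=\frac{x'(p)\otimes\Theta_p(\xi)}{df_p(\xi)^{2k}}
\]
defines a morphism $\psi$ from $\mathbb A$ to $V=\CC^{M+1}\otimes\CC^{M+1}$. Let $Z$ be the closure of the image of $\mathbb A$ in $F'\times V$, and put $Z_0=Z\cap(F'\times\{0\})$.

For every $(p,u)\in Z\setminus Z_0$ the tensor $u$ is decomposable, its first factor represents $p$, and its second factor represents a point of $F$. Hence the proper morphism $Z\to V$ is injective on $Z\setminus Z_0$. For general $p$ the fibre $Z_p$ is the closure of $\psi(\mathbb A_p)$, so it does not contain $0$ by the claim. Thus $Z_0$ is a proper closed subset of $F'$. Moreover, the fibres of $Z_p\to F$ are closed subsets of affine lines missing the origin, so they are finite. Therefore $\dim Z_p\le d$.

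Take a nonzero class in $H^{2d'}(F',\QQ)$. Its pull-back to $\mathbb A$ is nonzero, hence so is its pull-back to $Z$. The latter vanishes on $Z_0$ for dimension reasons. It follows that $H^{2d'}(Z,Z_0;\QQ)\ne0$. On the other hand, let $\overline Z\subset V$ be the image of $Z$, and $\iota$ the inclusion of $\overline Z\setminus\{0\}$ in $\overline Z$. By properness,
\[
H^i(Z,Z_0;\QQ)=H^i(\overline Z,\iota_!\QQ).
\]
The cohomology of a constructible sheaf on an affine variety vanishes in degrees above the dimension \cite[Theorem 3.1.13]{Laz}. So $2d'\le\dim Z=d'+\dim Z_p$, that is,
\[
d'\le\dim Z_p\le d .
\]
Exchanging the models we get $d\le d'$. Hence $\dim Z_p=d$, and $\Theta_p$ dominates $F$.

By (\ref{top}), the pairs $\bigl(y,[(P_y)_{2k}(\xi)]\bigr)$ form a dense constructible subset of $Y\times F$. By Lemma~\ref{curve} the two points of a general such pair are joined by a conic. So a general point $q\in F\subset X$ is joined by a conic to a general point of $Y$.
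\end{proof}

To describe extremal pairs we use the theorem of K.~Cho, Y.~Miyaoka and N.~Shepherd-Barron \cite{CMSB}, see also \cite{Keb}. It concerns a maximal dominating family of rational curves on a smooth projective $n$-fold whose members through a general point form a proper family. The anticanonical degree of such a family is at most $n+1$, and equality holds only for $\PP^n$.

\begin{proposition}\label{quadric}
Let $(Y,X)$ be an extremal pair.
\begin{itemize}
\item[(a)] If $Y$ is smooth, then $(Y,A)\cong(\PP^n,\cO(2))$.
\item[(b)] If $Y$ is normal and $A=L^m$ with $m\ge2$, then $m=2$ and $(X,L|_X)$ is a quadric $(Q^{n-1},\cO(1))$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) Take an irreducible family of conics through $q$ that dominates $Y$. Its general member $C$ is very free \cite[II.3.10]{Kol}, so $-K_Y\cdot C\ge n+1$. The deformations of $C$ through a general point cannot split, since no line passes through that point. Hence $Y\cong\PP^n$. It has a conic and is not covered by lines, so $A=\cO(2)$.

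(b) Since there is a conic, $m=2$, and $(Y,L)$ is covered by lines through $q$. Take $\ev\colon\cU\to Y$ as in Lemma~\ref{lines}(d). Only finitely many fibres of $\cU$ meet the preimage of the singular locus of $Y$. Let $\cU^\circ$ be their complement. A general fibre gives a very free curve $C$, whose deformations through $q$ form a family of dimension $-K_Y\cdot C-2\ge n-1$. By bend-and-break this dimension is at most $n-1$. Hence $-K_Y\cdot C=n+1$.

The pull-back of $K_Y+(n+1)L$ to $\cU^\circ$ is trivial on the fibres and on $\sigma$, so it is trivial. The removed lines are not contained in $X$ and meet it in a finite set. By adjunction, the divisor $K_X+(n-1)L|_X$ has degree zero on all curves in $X$ avoiding this set and $q$. These include general complete intersection curves, so the divisor is numerically trivial by the Hodge index theorem. Thus $X$ is a Fano variety with $-K_X=(\dim X)L|_X$. It is a quadric by the Kobayashi--Ochiai theorem \cite{KO}.
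\end{proof}

\section{Extension of models}\label{extension}
Let $(X,N)$ be a smooth polarized variety. Consider the sheaf of graded algebras $\cS=\bigoplus_{k\in\ZZ}N^k$, and denote by $\cD_m$ the sheaf of its derivations of degree $-m$. This is a vector bundle, $\cD_m=\cD_0\otimes N^{-m}$, and there is an exact sequence
\begin{equation}\label{atiyah}
0\to N^{-m}\to\cD_m\to T_X\otimes N^{-m}\to0 .
\end{equation}
We use the same notation in families, with derivations linear over the base.

\begin{lemma}\label{nosections}
Suppose that $\dim X\ge2$ and $X$ is not covered by lines. Let $\pi\colon H\to X$ be a finite surjective morphism from a normal variety. Then $H^0(H,\pi^*\cD_m)=0$ for all $m\ge1$.
\end{lemma}
\begin{proof}
Otherwise $\pi^*(T_X\otimes N^{-m})$ has a nonzero section, by (\ref{atiyah}). The product of its Galois conjugates is a nonzero section of $S^rT_X\otimes N^{-mr}\subset T_X^{\otimes r}\otimes N^{-mr}$, where $r=\deg\pi$. By a theorem of S.~Druel and M.~Paris \cite[Theorem~B]{DP}, applied to the ample bundle $(N^m)^{\oplus r}$, such a section exists only if $(X,N^m)$ is a projective space or a quadric polarized by $\cO(1)$. Both are covered by lines.
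\end{proof}

\begin{proposition}\label{construct}
Let $(\cY,\cX)$ be a model whose special fibre $Y$ is normal and not covered by lines. Let $(\cX',\cN')$ be a smooth projective polarized $R$-scheme whose generic fibre is identified with $(X_K,N_K)$. Then, after adjoining a root of $t$, the scheme $\cX'$ is the divisor of a model $(\cY',\cX')$ of $(Y_K,X_K)$ whose special fibre is not covered by lines.
\end{proposition}
\begin{proof}
The variety $Y_K$ is normal. By Lemma~\ref{lines}, none of $Y_K$, $X_K$, $X'$ is covered by lines. Let $\cS$ and $\cD_m$ be the above sheaves for $(\cX',\cN')$. Fix a finite affine cover $\{U_i\}$ of $\cX'$ that trivializes $\cN'$ and whose members meet the special fibre $X'$. Denote by $(C^\bullet_m,\delta)$ the \v Cech complex of $\cD_m$. Its reduction modulo $t$ is the corresponding complex on $X'$. For a variable $f$ of degree one, $\cS[\![f]\!]$ stands for the graded algebra with components $\prod_{j\ge0}f^j(\cN')^{k-j}$.

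\smallskip\emph{Step 1. The formal neighbourhood.}
Put $S=\bigoplus_kH^0(Y_K,A^k)$, and let $f\in S_1$ be the equation of $X_K$. Since $Y_K$ is normal, $H^i(Y_K,A^{-j})=0$ for $i\le1$ and $j\gg0$. Hence $S$ is also the algebra of sections of the completion of $\bigoplus_kA^k$ along $X_K$. By smoothness, over each $U_{i,K}$ this completion is isomorphic to $\cS_K[\![f]\!]$. The transition maps are $f$-linear graded automorphisms that are identical modulo $f$. So they have the form
\[
\theta_{ij}=\exp\Bigl(\sum_{m\ge1}f^m\eta^{(m)}_{ij}\Bigr),\qquad \eta^{(m)}\in C^1_m\otimes K .
\]
Changing the trivializations in order $m$, we can add any coboundary to $\eta^{(m)}$ without affecting the lower terms.

Call a cochain \emph{reduced} if it is zero or equals $t^a\eta$, where $\eta\in C^1_m$ is not a coboundary modulo $t$. By Lemma~\ref{nosections}, the map $\delta\colon C^0_m\to C^1_m$ is injective modulo $t$, so its cokernel is torsion-free. This cokernel is an extension of a submodule of $C^2_m$ by the finitely generated module $H^1(\cX',\cD_m)$. Hence it has no nonzero infinitely $t$-divisible elements. It follows that every element of $C^1_m\otimes K$ differs from a reduced one by a coboundary. By induction on $m$, we may assume that all the $\eta^{(m)}$ are reduced.

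\smallskip\emph{Step 2. Rescaling.}
Choose $m_0$ such that $H^1(X',\cD_m|_{X'})=0$ for $m>m_0$. This is possible since $\dim X'\ge2$. Let $\gamma\in\QQ$, and adjoin $t^\gamma$ to $R$. We claim that if the cochains $t^{\gamma m}\eta^{(m)}$ are integral for $m\le m_0$, then they are integral for all $m$. Indeed, let $m>m_0$. The identities $\theta_{ij}\theta_{jl}=\theta_{il}$ express $\delta(t^{\gamma m}\eta^{(m)})$ as a rational combination of brackets of the preceding cochains, so it is integral by induction. If $t^{\gamma m}\eta^{(m)}=t^a\eta$ with $a<0$ and $\eta$ as above, then $\eta$ is a cocycle modulo $t$. It is then a coboundary modulo $t$, a contradiction.

If $\eta^{(m)}=0$ for all $m\le m_0$, the claim holds for every $\gamma$, and all the $\eta^{(m)}$ vanish. Then $S=\bigl(\bigoplus_kH^0(X_K,N^k)\bigr)[f]$, so $Y_K$ is a cone over $X_K$ and is covered by lines. This is not the case. Hence there is a least $\gamma$ for which all the $t^{\gamma m}\eta^{(m)}$ are integral. Fix it, and put $u=t^{-\gamma}f$. Now the $\theta_{ij}$ are automorphisms of $\cS[\![u]\!]$ over $R$. Their reductions modulo $t$ are of the form
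\begin{equation}\label{first}
\bar\theta_{ij}=\mathrm{id}+u^\mu\bar\eta_{ij}+\ldots,\qquad 0\ne[\bar\eta]\in H^1(X',\cD_\mu|_{X'})
\end{equation}
for some $\mu\ge1$, because $\gamma$ is minimal and the cochains are reduced.

\smallskip\emph{Step 3. Algebraization.}
Glue the algebras $\cS[\![u]\!]$ by means of the $\theta_{ij}$. Let $B_k$ and $B_k^1$ be the zeroth and first \v Cech cohomology of the component of degree $k$. Then $B=\bigoplus_kB_k$ is an $R$-subalgebra of $S$.

We have $B\otimes K=S$. Indeed, write $s\in S_k$ on $U_i$ as $\sum_ju^js_{i,j}$. Multiplying by a power of $t$, we make $s_{i,j}$ integral for $j\le k$. For $j>k$, the coboundary of $(s_{i,j})_i$ is expressed integrally through the preceding coefficients. The coboundary map on $0$-cochains of $(\cN')^{k-j}$ is injective modulo $t$, since negative line bundles have no sections. So all the $s_{i,j}$ are integral.

Multiplication by $u$ gives exact sequences
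\[
0\to B_{k-1}\to B_k\to H^0(\cX',(\cN')^k)\to B^1_{k-1}\to B^1_k\to H^1(\cX',(\cN')^k).
\]
For $k\ll0$ we have $H^1(\cX',(\cN')^{k-j})=0$ for all $j\ge0$, so $B_k^1=0$ by successive approximation. Hence all the $B^1_k$ are finitely generated $R$-modules. For $k\gg0$ the maps $B^1_{k-1}\to B^1_k$ are surjective, and by the Noetherian property they are eventually bijective. Thus $B/uB$ is a subalgebra of $\bigoplus_kH^0(\cX',(\cN')^k)$ and coincides with it in large degrees. Therefore $B/uB$ and $B$ are finitely generated.

The scheme $\Proj B$ is flat and projective over $R$. Its generic fibre is $Y_K$, and the zero scheme of $u$ is $\cX'$. The sheaf $\cO(1)$ is invertible. Indeed, it is generated by $u$ outside $\cX'$, and near a point of $\cX'$ by a ratio of elements of two consecutive large degrees. So $\cX'$ is an ample Cartier divisor, and $\Proj B$ is smooth over $R$ along it. The completion of $\bigoplus_k\cO(k)$ along $\cX'$ maps to the glued algebra. This map is an isomorphism, because it is so modulo $u$.

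Let $\cY'$ be the normalization of $\Proj B$. It has the same generic fibre and the same neighbourhood of $\cX'$. Every component of its special fibre $Y'$ meets the connected divisor $X'$, along which $Y'$ is smooth. Hence $Y'$ is irreducible and generically reduced. It is reduced since $\cY'$ is normal. Thus $(\cY',\cX')$ is a model.

\smallskip\emph{Step 4. Absence of lines.}
Suppose that $Y'$ is covered by lines. By Lemma~\ref{lines}(b), a general member of an irreducible covering family meets the finite singular locus. So $Y'$ is covered by lines through one point $q\notin X'$. Take $\ev\colon\cU\to Y'$ as in Lemma~\ref{lines}(d). The divisor $\ev^*X'$ has degree one on the fibres and is disjoint from $\sigma$. Hence it is a section, and it defines a finite surjective morphism $\pi\colon H\to X'$. The complement $\cU\setminus\sigma$ is the total space of $\pi^*N'$, with zero section $\ev^*X'$.

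Let $\bar\cS=\cS|_{X'}$. Completing $\ev$ along the zero section, we obtain $u$-linear graded homomorphisms
\[
\psi_i\colon\bar\cS[\![u]\!]\to(\pi^*\bar\cS)[\![u]\!]\quad\text{over } U_i,\qquad \psi_j=\psi_i\circ\bar\theta_{ij}.
\]
On $\bar\cS$ they have the form $\psi_i=\pi^*+\sum_{m\ge1}u^m\psi_i^{(m)}$. If the terms of orders $1,\ldots,m-1$ vanish, then $\psi_i^{(m)}$ is a derivation, that is, a local section of $\pi^*\cD_m$. For $m<\mu$ these sections glue by (\ref{first}), so they vanish by Lemma~\ref{nosections}. For $m=\mu$ we get $\psi_j^{(\mu)}-\psi_i^{(\mu)}=\pi^*\bar\eta_{ij}$. Taking the trace of $\pi$, we see that $\bar\eta$ is a coboundary. This contradicts (\ref{first}).
\end{proof}

\begin{remark}\label{nonzero}
Apply (\ref{first}) to a constant family. It shows that if $(Y,X)$ is a pair with $Y$ normal and not covered by lines, then $H^1(X,\cD_m)\ne0$ for some $m\ge1$.
\end{remark}

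\begin{corollary}\label{unique}
Under the assumptions of Proposition~\ref{construct}, suppose that $(Y,X)$ is not extremal. Then the identification of the generic fibres extends to an isomorphism $\cX\cong\cX'$.
\end{corollary}
\begin{proof}
After adjoining a root of $t$ this follows from Proposition~\ref{construct} and Theorem~\ref{twomodels}. The closure of the graph commutes with flat base change, so the isomorphism descends to $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{models}]
By Proposition~\ref{quadric}(a) the pair $(Y,X)$ is not extremal, and Corollary~\ref{unique} applies.
\end{proof}

\section{Vector fields}\label{fields}
\begin{proposition}\label{novector}
Let $(Y,X)$ be a non-extremal pair, where $Y$ is normal and not covered by lines. Then $H^0(X,T_X)=0$.
\end{proposition}
\begin{proof}
Apply Corollary~\ref{unique} to the constant family, with the generic fibres identified by a $K$-point of $\Aut(X,N)$. We see that every such $K$-point is an $R$-point. Since the group is affine, it is finite.

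A connected linear group acting on $X$ preserves the class of $N$. So by Chevalley's theorem $J=(\Aut X)^\circ$ is an abelian variety. Assume that $\dim J>0$. We will show that $H^1(X,\cD_m)=0$ for all $m\ge1$, contrary to Remark~\ref{nonzero}.

The orbit maps $o_x\colon J\to X$ are finite, since the stabilizers of points under a faithful action are affine. Fix $x_0\in X$ and put $N_1=o_{x_0}^*N$. The morphism
\[
\nu\colon X\to\Pic^0J,\qquad x\mapsto o_x^*N\otimes N_1^{-1},
\]
is equivariant with respect to the isogeny $J\to\Pic^0J$ defined by the ample bundle $N_1$. Hence $\nu$ is smooth. For a connected component $Z$ of $\nu^{-1}(0)$, the action map $\pi\colon J\times Z\to X$ is finite and \'etale. By the seesaw principle $\pi^*N=N_1\boxtimes N_2$, where $N_2=N|_Z$. Denote by $\cD^Z_m$ the sheaf $\cD_m$ for $(Z,N_2)$. Since $T_J$ is trivial, there is an exact sequence
\[
0\to N_1^{-m}\boxtimes\cD^Z_m\to\pi^*\cD_m\to(\pi^*N^{-m})^{\oplus\dim J}\to0 .
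\]
The right term has no $H^1$ by the Kodaira vanishing theorem. For the left term, $H^1$ equals
\[
H^1(J,N_1^{-m})\otimes H^0(Z,\cD^Z_m).
\]

The first factor vanishes if $\dim J\ge2$. Let $\dim J=1$, so that $\dim Z\ge1$. The variety $Z$ is not covered by lines, for otherwise so would be $X$ and $Y$. If $\dim Z\ge2$, the second factor vanishes by Lemma~\ref{nosections}. If $Z$ is a curve, it vanishes by (\ref{atiyah}) unless $(Z,N_2)=(\PP^1,\cO(2))$ and $m=1$. In that case $\cD_1^Z=\cO(-1)^{\oplus2}$ has no sections either. Thus $H^1(J\times Z,\pi^*\cD_m)=0$, and its direct summand $H^1(X,\cD_m)$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The vanishing follows from Propositions~\ref{quadric}(a) and~\ref{novector}. If $X$ is a Fano variety, then $\Aut X$ is a linear algebraic group with zero Lie algebra, so it is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{multiple}]
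Since $Y$ is smooth along $X$, we may replace $Y$ by its normalization. There are no lines with respect to $A=L^m$. It remains to apply Propositions~\ref{quadric}(b) and~\ref{novector}.
\end{proof}

\section{Complete intersections and stability}
Theorem~\ref{multiple} imposes no conditions on the singularities of $Y$. This allows us to pass to higher codimension.

\begin{corollary}\label{ci}
Let $D_1,\ldots,D_c$ be ample Cartier divisors on a projective variety $Z$, and let $X=D_1\cap\ldots\cap D_c$ be smooth of dimension $\dim Z-c\ge2$. Suppose that $D_c\in|L^m|$ with $m\ge2$. Then $H^0(X,T_X)=0$, unless $m=2$ and $(X,L|_X)$ is a quadric.
\end{corollary}
\begin{proof}
The intersection $X$ is connected \cite[Theorem 3.3.3]{Laz}. The scheme $Y=D_1\cap\ldots\cap D_{c-1}$ is smooth along $X$, and each of its components meets $X$. Hence $Y_{\rm red}$ is a variety, and Theorem~\ref{multiple} applies to it.
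\end{proof}

For instance, consider smooth complete intersections of dimension at least two in a Grassmannian, or in any rational homogeneous variety of Picard number one. Apart from quadrics, only linear sections can carry vector fields.

The next statement generalizes the stability of smooth hypersurfaces in $\PP^n$, and we follow Mumford's argument \cite[Proposition 4.2]{GIT}.

\begin{corollary}
Let $(Y,A)$ be as in Theorem~\ref{main}, with $A$ very ample. Let a semisimple group $\Gamma$ act on $(Y,A)$ with finite kernel. Then every smooth member of $|A|$ is a stable point for the action of $\Gamma$.
\end{corollary}
\begin{proof}
The dual variety of $Y$ is a hypersurface in $|A|$. Otherwise, by biduality, $Y$ would be swept out by linear spaces of positive dimension. The equation of this hypersurface is $\Gamma$-invariant, and its complement $U$ consists of the smooth members.

Let $X\in U$. Apply Theorem~\ref{twomodels} and Proposition~\ref{quadric}(a) to two constant models whose generic fibres are identified by a $K$-point of the stabilizer of $X$. As in Proposition~\ref{novector}, we see that this stabilizer is finite. So all orbits in the affine set $U$ have dimension $\dim\Gamma$, and hence are closed in $U$.
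\end{proof}

\begin{example}
Let $Y$ be a flag variety of dimension $n\ge3$, and suppose that all coefficients of $A$ in the basis of fundamental weights of $\Pic Y$ are at least $2$. Then there are no lines. Apart from the case $(\PP^n,\cO(2))$, every smooth member of $|A|$ is stable and has no vector fields. For products of projective spaces of dimensions at least two the vanishing is \cite[Theorem 1.3(1)]{BN}.

Similarly, let $(Y,A)$ be a smooth polarized toric variety whose polytope has no edges of lattice length one. A line would degenerate to an invariant line, so there are none. Theorem~\ref{main} applies with the same exception.
\end{example}

\begin{example}
Lines cannot be allowed, however positive $A$ is in the other directions. For $r\ge2$ and any $d\ge1$, the ample divisor
\[
X=\{x_0y_0^d+\ldots+x_ry_r^d=0\}\subset\PP^r\times\PP^r
\]
is smooth and carries an action of an $r$-dimensional torus. On the other hand, $\PP^1\times\PP^{2r}$ is covered by lines with respect to $\cO(1,2)$, but no smooth member of this system has vector fields \cite[Theorem 1.3(2)]{BN}. Finally, a plane cubic shows that the assumption $n\ge3$ in Theorems~\ref{main} and~\ref{multiple} is necessary.
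\end{example}

\end{document}
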